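# Every separable Banach space without $c_0$ embeds into a separable indecomposable space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every separable Banach space not containing $c_0$ embeds isometrically into a separable $\mathcal L_\infty$-space on which every operator is a scalar multiple of the identity plus a weakly compact operator. Hence a separable Banach space embeds into a separable indecomposable space if and only if it does not contain $c_0$. This solves a problem of Argyros and Raikoftsalis, who proved the embedding theorem for reflexive spaces.

## 1. Introduction

An infinite-dimensional Banach space is *indecomposable* if it is not the direct sum of two infinite-dimensional closed subspaces. The first examples are due to Gowers and Maurey [GM]. The best previous results I know on subspaces of indecomposable spaces are the following.

* Argyros and Raikoftsalis [AR] proved that every separable reflexive space is a quotient of a reflexive hereditarily indecomposable space. By duality, every separable reflexive space embeds into a separable reflexive indecomposable space.
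* Argyros, Freeman, Haydon, Odell, Raikoftsalis, Schlumprecht and Zisimopoulou [A7] embedded every separable uniformly convex space into a separable space on which every operator is scalar plus compact. Their result extends to separable reflexive spaces of Szlenk index $\omega$.
* Argyros, Haydon and Raikoftsalis constructed a scalar-plus-compact space containing $\ell_1$, as reported in [AR] and [AH].
* Koszmider and Silber [KS] embedded every space of density at most continuum with no quotient isomorphic to $\ell_\infty$ into an indecomposable $C(K)$-space. These superspaces are necessarily nonseparable.

By Sobczyk's theorem, a separable space containing $c_0$ is decomposable. The following question is called in [AR] the "ultimate problem" on this subject; see also [AH, KS].

> Does every separable Banach space not containing $c_0$ embed into a separable indecomposable space?

We answer it affirmatively. The scalar field $\mathbb K$ is $\mathbb R$ or $\mathbb C$, and operators are bounded and linear.

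**Theorem A.** *Let $X$ be a separable Banach space with no subspace isomorphic to $c_0$, and let $\varepsilon>0$. Then $X$ embeds isometrically into a separable infinite-dimensional $\mathcal L_{\infty,1+\varepsilon}$-space $Z$ on which every operator has the form $\lambda I+W$, with $\lambda\in\mathbb K$ and $W$ weakly compact. Moreover, $W$ is strictly singular, $W^2$ is compact, and $Z$ is indecomposable.*

**Corollary B.** *A separable Banach space embeds into a separable indecomposable space if and only if it does not contain $c_0$.*

Thus reflexivity in the embedding theorem of [AR] is replaced by the optimal hypothesis. The theorem applies, for example, to $L_1[0,1]$, to $\ell_1\oplus\ell_2$, and to every separable dual space. "Weakly compact" cannot be replaced by "compact" (Section 7). The space $Z$ is never reflexive, so we do not reprove the further conclusion of [AR] that a reflexive $X$ has a reflexive indecomposable superspace.

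**Method and credits.** We use the extension scheme of Bourgain and Delbaen [BD], combined with Maurey–Rosenthal coding [MR, GM] as in Argyros and Haydon [AH]. As in [A7], the coded functionals annihilate $X$, so the coding controls operators only modulo $X$.

The main difficulty is therefore to control operators with values in $X$. We construct a class of *test families* that detects every operator on $Z$ which is not weakly compact. We arrange that these families satisfy upper $c_0$-estimates on Schreier sets of an order too high for $X$.

Choosing a Schreier order beyond an index of the given space is also a step in [AR]. Lemma 2 is a game version of the repeated averages of [AMT]. An asymptotic $c_0$ $\mathcal L_\infty$-space not containing $c_0$ was constructed in [AGM].

**Classical results used.** Besides elementary functional analysis, we use the following.

* A space not containing $c_0$ has no divergent weakly unconditionally Cauchy series (Bessaga–Pełczyński; see [AK]).
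* A closed well-founded tree on a Polish space has countable rank [K, Theorem 31.1].
* Let $K$ be compact. If a bounded set $\mathfrak M\subset M(K)$ is not relatively weakly compact, there are $\delta>0$, measures $\mu_n\in\mathfrak M$ and disjoint open sets $U_n$ with $|\mu_n(U_n)|>\delta$ (Grothendieck; see [AK]).
* $\mathcal L_\infty$-spaces have the Dunford–Pettis property [B]. Hence a weakly compact operator on such a space is strictly singular and has compact square.

Fix $X$ and $\varepsilon$ as in Theorem A. Write $\mathbb N=\{1,2,\dots\}$ and $\mathbb N_0=\mathbb N\cup\{0\}$.

## 2. Schreier families

The Schreier families $\mathcal S_\beta$, $\beta<\omega_1$, of [AA] consist of finite subsets of $\mathbb N$, and all contain $\emptyset$. Their nonempty members are defined recursively.

* The nonempty members of $\mathcal S_0$ are the singletons.
* Those of $\mathcal S_{\beta+1}$ are the unions of sets $F_1<\dots<F_L$ in $\mathcal S_\beta$ with $L\le\min F_1$.
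* For limit $\beta$, fix successor ordinals $\beta_n$ strictly increasing to $\beta$. Then $F\in\mathcal S_\beta$ if and only if $F\in\mathcal S_{\beta_n}$ for some $n\le\min F$.

We use three standard facts.

**(S1)** $\mathcal S_\beta$ is closed under subsets. It is also *spreading*: if $\{k_1<\dots<k_d\}\in\mathcal S_\beta$ and $k_i\le l_i$, then $\{l_1<\dots<l_d\}\in\mathcal S_\beta$.

**(S2)** If $\zeta\le\beta$, there is $p$ such that every $F\in\mathcal S_\zeta$ with $\min F>p$ belongs to $\mathcal S_\beta$.

**(S3)** Ordered by end-extension, $\mathcal S_\beta$ is a well-founded tree of rank at least $\beta$.

**Lemma 1.** *There is $\alpha<\omega_1$ such that no sequence $(y_n)$ in $X$ satisfies both*
$$\inf_n\|y_n\|>0\quad\text{and}\quad \sup\Big\{\Big\|\sum_{n\in F}c_ny_n\Big\|:F\in\mathcal S_\alpha,\ |c_n|\le1\Big\}<\infty .$$

*Proof.* For $C\in\mathbb N$, let $\mathcal T_C$ be the closed tree of finite sequences $(y_1,\dots,y_k)$ in $X$ such that $\|y_i\|\ge1$ and $\|\sum c_iy_i\|\le C$ whenever all $|c_i|\le1$. By the Bessaga–Pełczyński theorem it is well-founded, so it has countable rank. Choose $\alpha$ larger than all these ranks.

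Given a sequence as in the statement, rescale it so that $\|y_n\|\ge1$. Then $F\mapsto(y_n)_{n\in F}$ maps $\mathcal S_\alpha$ into some $\mathcal T_C$ and preserves proper extension. This contradicts (S3). ∎

We fix this $\alpha$.

Consider the following infinite game. In round $i$, Player I chooses a rational *weight* $a_i\in(0,1]$ and a *threshold* $p_i\in\mathbb N$. Player II then chooses integers $q_i,\eta_i$ with $p_i<q_i<\eta_i$, and with $\eta_{i-1}<q_i$ if $i>1$. The *atoms* of a play are the sets
$$A_k=\{i:k-1<a_1+\dots+a_i\le k\},\qquad k\in\mathbb N.$$

**Lemma 2.** *For every $\beta<\omega_1$, Player I has a strategy ensuring that:*

* **(G1)** *each $A_k$ is finite and $\sum_{i\in A_k}a_i=1$;*
* **(G2)** *$\{q_i:i\in A_k\}\in\mathcal S_\beta$ for each $k$;*
* **(G3)** *$\sum_{i:\,\eta_i\in F}a_i\le2$ for each $F\in\mathcal S_\beta$.*

*Proof.* A *run* is a finite sequence of consecutive rounds of total weight $1$. The *mass* of $F$ in a run is the sum of $a_i$ over the rounds of that run with $\eta_i\in F$. Player I may always raise the thresholds prescribed by a strategy, since this only restricts Player II.

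Assume the lemma for all $\zeta<\beta$. We first note:

$(\dagger)$ For $\zeta<\beta$, $p\in\mathbb N$ and $\delta>0$, Player I can force a run in which all $q_i>p$, the set of the $q_i$ is in $\mathcal S_{\zeta+1}$, and each $F\in\mathcal S_\zeta$ has mass at most $\delta$.

Indeed, take an integer $L\ge2/\delta$. Follow the strategy for $\zeta$ during its first $L$ atoms, dividing its weights by $L$ and raising its thresholds to at least $\max(p,L)$.

Next we claim:

$(*)$ For $p\in\mathbb N$ and $\delta>0$, Player I can force a run in which the set of the $q_i$ is in $\mathcal S_\beta$, and each $F\in\mathcal S_\beta$ with $\min F\le p$ has mass at most $\delta$.

If $\beta=0$, play one round with weight $1$ and threshold $p$.

If $\beta=\zeta+1$, such an $F$ is a union of at most $p$ members of $\mathcal S_\zeta$. Use $(\dagger)$ with $\delta/p$.

If $\beta$ is a limit, write $\beta_{p+1}=\zeta+1$. By (S2), choose $p'\ge p$ such that every member of $\mathcal S_{\beta_1}\cup\dots\cup\mathcal S_{\beta_p}$ contained in $(p',\infty)$ is in $\mathcal S_\zeta$. Use $(\dagger)$ with $\zeta,p',\delta$. The set of the $q_i$ is in $\mathcal S_{\beta_{p+1}}$ and has minimum at least $p+1$, so it is in $\mathcal S_\beta$. If $F\in\mathcal S_\beta$ and $\min F\le p$, then $F\cap(p',\infty)$ belongs to $\mathcal S_\zeta$ and has the same mass as $F$. This proves $(*)$.

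Now play successive runs given by $(*)$. In the $k$-th run take $\delta=2^{-k}$, and let $p$ be the last $\eta_i$ played before it ($p=1$ for $k=1$). The runs are the atoms, so (G1) and (G2) hold. For $F\in\mathcal S_\beta$, the first run giving $F$ positive mass contributes at most $1$. Each later run, with index $k$, contributes at most $2^{-k}$. This gives (G3). ∎

## 3. The space $Z$

Choose $0<\theta\le1/8$ with $(1-\theta)^{-1}<1+\varepsilon$. Put
$$\theta_1=\theta,\qquad\theta_{j+1}=2^{-j}\theta_j.$$
Choose recursively $0<\rho_1<\rho_2<\dots<1$ and $n_j\in\mathbb N$, with $\rho_j$ chosen before $n_j$, so that
$$(1+n_1+\dots+n_{j-1})^{1-\rho_j}\le2,\qquad \frac1{\theta_jn_j}\le2^{-j}n_j^{-\rho_j}.\tag{1}$$

Let $\Delta=\{0,1\}^{\mathbb N}$. For $q\in\mathbb N_0$, let $C_q\subset C(\Delta)$ consist of the functions depending only on the first $q$ coordinates. Regard $X$ isometrically as a subspace of $C(\Delta)$.

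Let $V$ be the vector space of scalar functions on $\Delta\sqcup\mathbb N_0$ that are continuous on $\Delta$. Write $\|z\|$ for the supremum of $|z|$, possibly infinite, and $\|z\|_r$ for its supremum over $\Delta\cup\{0,\dots,r\}$. We regard $X$ as a subspace of $V$ by extending its elements by zero on $\mathbb N_0$.

An *$r$-functional* is a linear functional $f$ on $V$ with $|f(z)|\le\|z\|_r$. The $r$-functionals form the dual ball of the separable space $C(\Delta)\oplus_\infty\ell_\infty^{r+1}$. They therefore form a compact metrizable set for pointwise convergence on $V$.

### Labels and rules

Call the elements of $\mathbb N_0$ *nodes*. Each node $\gamma\ge1$ will receive four labels:

* a *parent* $\gamma^-<\gamma$;
* a rational *weight* $a(\gamma)\in[0,1]$;
* a *level* $j(\gamma)\in\mathbb N$;
* a $(\gamma-1)$-functional $f_\gamma$.

Put $j(0)=1$ and $b_\gamma=\theta_{j(\gamma)}a(\gamma)\le\theta$. Let
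$$[\gamma]=\{\gamma,\gamma^-,\gamma^{--},\dots\}\setminus\{0\},\qquad[0]=\emptyset .$$
The labels will satisfy the following rules at every $\gamma\ge1$.

* **(R1)** $j(\gamma)=j(\gamma^-)$ or $j(\gamma)=\gamma^-+1$.
* **(R2)** $\sum_{\eta\in[\gamma],\,j(\eta)=j}a(\eta)\le n_j$ for every $j$.
* **(R3)** $\sum_{\eta\in[\gamma]\cap F}a(\eta)\le2$ for every $F\in\mathcal S_\alpha$.

For $q\in\mathbb N_0$, the labels define
$$Z_q=\{z\in V:\ z|_\Delta\in C_q,\ \ z(\gamma)=z(\gamma^-)+b_\gamma f_\gamma(z)\text{ for all }\gamma>q\}.$$
These spaces increase with $q$. An element of $Z_q$ is freely and uniquely determined by $z|_\Delta\in C_q$ and $z(0),\dots,z(q)$.

For $\xi\le r$, let $\Phi(\xi,r)$ be the set of $r$-functionals vanishing on $X+Z_\xi$. The restriction of $Z_\xi$ to $\Delta\cup\{0,\dots,r\}$ depends only on the labels of the nodes up to $r$. Hence so does $\Phi(\xi,r)$. As soon as those labels are assigned, fix a dense sequence $(f_{\xi,r,l})_{l\in\mathbb N}$ in $\Phi(\xi,r)$.

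### Assigning the labels

A *request* is a tuple $(\xi,r,l,a,j)$ with $\xi\le r$ in $\mathbb N_0$, $l,j\in\mathbb N$ and $a\in[0,1]\cap\mathbb Q$. Fix a list in which every request occurs infinitely often.

At stage $\gamma\ge1$, consider the $\gamma$-th request $(\xi,r,l,a,j)$. *Grant* it if $r<\gamma$ and the labels
$$\gamma^-=\xi,\qquad a(\gamma)=a,\qquad j(\gamma)=j,\qquad f_\gamma=f_{\xi,r,l}$$
satisfy (R1)–(R3) at $\gamma$. In that case assign these labels. Otherwise give $\gamma$ parent $0$, weight $0$, level $1$ and functional $0$. In both cases the rules hold, and
$$f_\gamma\text{ vanishes on }X+Z_{\gamma^-}.\tag{2}$$

By induction, (R1) gives $j(\gamma)\le\gamma$ for $\gamma\ge1$, and shows that levels are nondecreasing along each $[\gamma]$. It also gives the following coding property:
$$\text{if }j(\gamma)=j\ge2,\text{ then }j-1\in[\gamma]\text{ and every }\eta\in[\gamma]\text{ with }\eta>j-1\text{ has level }j.\tag{3}$$

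For $\eta\ge1$ put
$$I_\eta=\{q\in\mathbb N_0:\eta^-\le q<\eta\}.$$
The intervals $I_\eta$, $\eta\in[\gamma]$, partition $\{0,\dots,\gamma-1\}$.

**Lemma 3.** *If $z\in Z_q$, $\eta\in[\gamma]$ and $q\in I_\eta$, then*
$$z(\gamma)=z(\eta^-)+b_\eta f_\eta(z).\tag{4}$$
*Consequently $\|z\|\le(1-\theta)^{-1}\|z\|_q$ for all $z\in Z_q$.*

*Proof.* The right side of (4) equals $z(\eta)$. If $\zeta\in[\gamma]$ and $\zeta>\eta$, then $\zeta^->q$. So $f_\zeta(z)=0$ by (2), and $z(\zeta)=z(\zeta^-)$. This proves (4). It follows that $\|z\|_r\le\|z\|_q+\theta\|z\|_r$ for every $r\ge q$. ∎

Define $Z$ to be the closure of $\bigcup_qZ_q$ in $C(\Delta)\oplus_\infty\ell_\infty(\mathbb N_0)$. By Lemma 3, $Z_q$ is $(1-\theta)^{-1}$-isomorphic to $\ell_\infty^{2^q+q+1}$. Hence $Z$ is a separable infinite-dimensional $\mathcal L_{\infty,1+\varepsilon}$-space.

**Lemma 4.** *$X\subset Z$ isometrically.*

*Proof.* Let $x\in X$ and $g\in C_q$. Let $z\in Z_q$ equal $g$ on $\Delta$ and $0$ on $\{0,\dots,q\}$. For $\gamma>q$, (4) and (2) give $z(\gamma)=b_\eta f_\eta(z-x)$ for some $\eta$. Therefore
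$$\|z-x\|\le\max\{\|g-x\|_{C(\Delta)},\ \theta\|z-x\|\},$$
so $\|z-x\|\le\|g-x\|_{C(\Delta)}$. Since $\bigcup_q C_q$ is dense in $C(\Delta)$, we get $x\in Z$. ∎

We write $\bar z$ for the image of $z\in Z$ in $Z/X$.

## 4. Test families

Let $B$ be the set of all $t\subset\mathbb N$ such that $t\cap[1,\gamma]=[\gamma]$ for every $\gamma\in t$. It is closed in the product topology. Its finite members are the sets $[\gamma]$, and we identify the node $\gamma$ with $[\gamma]$. Then $K=\Delta\sqcup B$ is a zero-dimensional compact metrizable space containing $\Delta\sqcup\mathbb N_0$.

By (4), every $z\in Z_q$ is eventually constant along each infinite $t\in B$. So every $z\in Z$ extends to $K$ by $z(t)=\lim_{\gamma\in t}z(\gamma)$. On $B$ this extension is the pointwise limit of the continuous functions $t\mapsto z(t\cap[1,r])$. Thus $Z$ is isometrically a space of bounded Borel functions on $K$.

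Let $D_q$ consist of the functions $h\in C(K)$ such that $h|_\Delta\in C_q$ and, on $B$, $h(t)$ depends only on $t\cap[1,q]$. The indicator of any clopen subset of $K$ lies in $D_q$ for all large $q$.

For $h\in D_q$, let $J_qh$ be the element of $Z_q$ agreeing with $h$ on $\Delta\cup\{0,\dots,q\}$. Then $J_q:D_q\to Z_q$ is a linear bijection of norm at most $2$. By (4), $z=J_qh$ satisfies
$$z=h\text{ on }\Delta,\qquad z(t)=h(t)+\sum_{\eta\in t,\ q\in I_\eta}b_\eta f_\eta(z)\quad(t\in B).\tag{5}$$
The sum has at most one term. In particular, $\|z-h\|\le\theta\|z\|$.

Along an infinite $t\in B$ we have $b_\eta\to0$. Indeed, for each $j$, the weights of the nodes of $t$ of level below $j$ are summable by (R2), while $b_\eta\le\theta_j$ for the other nodes. For finite $t$, the sum in (5) is empty when $q$ is large. Thus, for every $t\in K$,
$$\lim_{q\to\infty}\ \sup\{|(J_qh)(t)-h(t)|:h\in D_q,\ \|h\|\le1\}=0.\tag{6}$$

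**Lemma 5.** *The operator $R:M(K)\to Z^*$ given by $(R\mu)(z)=\int z\,d\mu$ is onto.*

*Proof.* Extend $\varphi\in Z^*$, with the same norm, to a functional $\tilde\varphi$ on the bounded Borel functions on $K$. Let $\mu$ represent $\tilde\varphi|_{C(K)}$, so that $\|\mu\|\le\|\varphi\|$. For $z=J_qh$,
$$|\varphi(z)-(R\mu)(z)|=\Big|\tilde\varphi(z-h)-\int(z-h)\,d\mu\Big|\le2\theta\|\varphi\|\|z\|.$$
By density, $\|\varphi-R\mu\|\le\|\varphi\|/4$. Repeat the argument with $\varphi-R\mu$, and sum the resulting series of measures. ∎

**Definition.** A *test family* is a family $(x_q)_{q\in Q}$, with $Q\subset\mathbb N$ infinite, such that
$$x_q=J_qh_q,\qquad h_q\in D_q,\qquad\sup_{t\in K}\sum_{q\in Q}|h_q(t)|<\infty.$$
It is *contractive* if this supremum is at most $1$.

The test families with a given index set form a vector space. Restricting a test family to an infinite subset of $Q$ gives a test family. A test family is bounded, and by (6) it tends to zero pointwise on $K$. By Lemma 5 and dominated convergence, **every test family is weakly null**.

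**Lemma 6.** *Let $S:Z\to Z$ be an operator which is not weakly compact, and let $Q\subset\mathbb N$ be infinite. There is a test family $(x_q)_{q\in Q'}$ with $Q'\subset Q$ and $\inf_q\|Sx_q\|>0$.*

*Proof.* By Gantmacher's theorem, the image under $S^*$ of the dual unit ball is not relatively weakly compact. By Lemma 5 this image equals $R(\mathfrak M)$ for a bounded set $\mathfrak M$, which cannot be relatively weakly compact.

Choose $\delta>0$, $\mu_n\in\mathfrak M$ and disjoint open sets $U_n$ with $|\mu_n(U_n)|>\delta$. Every open subset of $K$ is an increasing union of clopen sets, so we may assume the $U_n$ clopen.

By (6) and dominated convergence, $\int J_q1_{U_n}\,d\mu_n\to\mu_n(U_n)$ as $q\to\infty$. Choose $q_1<q_2<\dots$ in $Q$ so that $x_{q_n}=J_{q_n}1_{U_n}$ is defined and $|\int x_{q_n}\,d\mu_n|>\delta$. These vectors form a test family, and $\|Sx_{q_n}\|>\delta$. ∎

## 5. Upper estimates

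For every node $\gamma$ and every $F\in\mathcal S_\alpha$,
$$\sum_{\eta\in[\gamma],\ I_\eta\cap F\ne\emptyset}a(\eta)\le2.\tag{7}$$
To see this, choose one point of $F$ in each of these disjoint intervals $I_\eta$. Each chosen point is smaller than the corresponding $\eta$. By (S1), the nodes $\eta$ in the sum form a member of $\mathcal S_\alpha$, and (R3) applies.

Let $(x_q)_{q\in Q}$ be a contractive test family, and let $c_q$ be scalars. For finite $E\subset Q$, write $v_E=\sum_{q\in E}c_qx_q$. Summing (5) over $q\in E$ gives, for nonempty $E$,
$$\|v_E\|\le\max_{q\in E}|c_q|+\sup_\gamma\sum_{\eta\in[\gamma]}b_\eta|f_\eta(v_{E\cap I_\eta})|.\tag{8}$$

**Lemma 7.** *If $\emptyset\ne F\subset Q$ and $F\in\mathcal S_\alpha$, then $\|v_F\|\le2\max_{q\in F}|c_q|$.*

*Proof.* Let $M=\max_{E\subset F}\|v_E\|$. By (7) and (8), $M\le\max_{q\in F}|c_q|+2\theta M$. ∎

The next lemma is the only place where the choice of $\alpha$ is used.

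**Lemma 8.** *Let $S$ be an operator on $Z$ and $(x_q)$ a test family. If $\operatorname{dist}(Sx_q,X)\to0$, then $\|Sx_q\|\to0$.*

*Proof.* We may assume the family is contractive. If the conclusion fails, choose $q_1<q_2<\dots$ and $y_n\in X$ with $\|y_n-Sx_{q_n}\|\le2^{-n}$ and $\inf\|y_n\|>0$. For $F\in\mathcal S_\alpha$, the set $\{q_n:n\in F\}$ is in $\mathcal S_\alpha$ by (S1). Lemma 7 gives
$$\Big\|\sum_{n\in F}c_ny_n\Big\|\le2\|S\|+1\qquad\text{whenever all }|c_n|\le1.$$
This contradicts Lemma 1. ∎

Return to a contractive test family and scalars $c_q$. Let $F_1,\dots,F_d\subset Q$ be disjoint nonempty members of $\mathcal S_\alpha$, and let $\omega_1,\dots,\omega_d>0$. For $E\subset\bigcup_kF_k$ put
$$\tau(E)=\sum_{k:\ E\cap F_k\ne\emptyset}\omega_k .$$
Applying (7) to each $E\cap F_k$ gives, for every $\gamma$,
$$\sum_{\eta\in[\gamma]}a(\eta)\,\tau(E\cap I_\eta)\le2\tau(E).\tag{9}$$
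Hölder's inequality, (R2), (9) and (1) then give, for every $j$,
$$\sum_{\eta\in[\gamma],\ j(\eta)<j}a(\eta)\,\tau(E\cap I_\eta)^{\rho_j}\le(n_1+\dots+n_{j-1})^{1-\rho_j}(2\tau(E))^{\rho_j}\le4\tau(E)^{\rho_j}.\tag{10}$$

These two inequalities allow us to disregard the nodes of low level.

**Lemma 9.** *Fix $j\in\mathbb N$, $C>0$ and $C'\ge0$, and put $\psi(E)=C\tau(E)^{\rho_j}+C'\tau(E)$. Suppose that, for every nonempty $E\subset\bigcup_kF_k$ and every node $\gamma$,*
$$\max_{q\in E}|c_q|+\sum_{\eta\in[\gamma],\ j(\eta)\ge j}b_\eta|f_\eta(v_{E\cap I_\eta})|\le\psi(E).\tag{11}$$
*Then $\|v_E\|\le2\psi(E)$ for every $E\subset\bigcup_kF_k$.*

*Proof.* Let $M$ be the maximum of $\|v_E\|/\psi(E)$ over the finitely many nonempty $E$. By (9) and (10), the nodes of level below $j$ contribute to the sum in (8) at most
$$\theta M\sum_{\eta\in[\gamma],\ j(\eta)<j}a(\eta)\psi(E\cap I_\eta)\le4\theta M\psi(E).$$
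Thus $M\le1+4\theta M$, and $M\le2$. ∎

## 6. Operators act as scalars on test families

**Proposition 10.** *For every operator $T$ on $Z$ and every test family $(x_q)_{q\in Q}$,*
$$\operatorname{dist}(Tx_q,\ X+\mathbb Kx_q)\to0 .$$

*Proof.* Suppose not. After shrinking $Q$ and rescaling the family and $T$, we may assume that the family is contractive and that $y_q=Tx_q$ satisfies
$$\operatorname{dist}(y_q,X+\mathbb Kx_q)\ge6\qquad(q\in Q).$$
Both $(x_q)$ and $(y_q)$ are weakly null. Also $\liminf\|\bar x_q\|>0$. Otherwise Lemma 8, applied to the identity, would give $x_q\to0$ along an infinite set, and hence $y_q\to0$ along that set.

**Step 1.** *For each node $\xi$ and all large $q\in Q$,*
$$\operatorname{dist}(y_q,\ X+Z_\xi+\mathbb Kx_q)>2.\tag{12}$$

Otherwise, for infinitely many $q$, some vector $u_q=\bar y_q-\lambda_q\bar x_q$ is within distance $2$ of the finite-dimensional image $\bar Z_\xi$ of $Z_\xi$ in $Z/X$. We have $\|u_q\|\ge6$ and $|\lambda_q|\|\bar x_q\|\le\|u_q\|+\|y_q\|$. So $1/\|u_q\|$ and $\lambda_q/\|u_q\|$ are bounded, and $u_q/\|u_q\|$ is weakly null.

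Choose $e_q\in\bar Z_\xi$ within $1/3$ of $u_q/\|u_q\|$. A subsequence of $(e_q)$ converges in norm to some $e$, and $\|e\|\ge2/3$. Weak lower semicontinuity of the norm gives $\|e\|\le1/3$, a contradiction.

**Step 2.** *If (12) holds and $\delta>0$, there are $r\ge\xi$ and $l$ such that $f=f_{\xi,r,l}$ satisfies $|f(x_q)|<\delta$ and $\operatorname{Re}f(y_q)>2$.*

The quantities
$$\inf_{x\in X}\|z-x\|_r=\max\{\operatorname{dist}_{C(\Delta)}(z|_\Delta,X),\ |z(0)|,\dots,|z(r)|\}$$
define seminorms on $Z/X$ that increase to the quotient norm. By Dini's theorem, the convergence is uniform on the unit sphere of the span of $\bar Z_\xi$, $\bar x_q$ and $\bar y_q$. So for large $r$, (12) also holds for the distance defined by $\|\cdot\|_r$.

The Hahn–Banach theorem gives $g\in\Phi(\xi,r)$ with $g(x_q)=0$ and $g(y_q)>2$. Approximate $g$ by a member of the fixed dense sequence.

**Step 3: a vector whose image is large.** Fix $j,N\in\mathbb N$. Choose a node $\xi_0\ge j$ with parent $0$, weight $0$ and level $1$. Such nodes exist because the request $(0,0,1,0,1)$ is always granted. Put $\eta_0=\xi_0$.

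We play as Player II against the strategy of Lemma 2 for $\beta=\alpha$, choosing nodes $\eta_i$ with $\eta_i^-=\eta_{i-1}$. The rounds are grouped into $N$ consecutive *blocks*. When block $s$ begins, the last node chosen is $\xi_{s-1}$. Put
$$j_s=\xi_{s-1}+1.$$
Block $s$ consists of the next $n_{j_s}$ atoms, and its last node is called $\xi_s$. Note that $j<j_1<\dots<j_N$.

In round $i$ of block $s$, Player I announces $a_i$ and $p_i$. Write $b=\theta_{j_s}a_i>0$. We make four choices.

1. Choose $q_i\in Q$ with $q_i>\max(p_i,\eta_{i-1})$, so large that $|y_{q_i}(\eta_{i-1})|<b/2$ and (12) holds for $q=q_i$ and $\xi=\eta_{i-1}$.
2. By Step 2, choose $f=f_{\eta_{i-1},r,l}$ with $|f(x_{q_i})|<2^{-i}$ and $\operatorname{Re}f(y_{q_i})>2$.
3. Choose $r'$ and $y'\in Z_{r'}$ with $\|y_{q_i}-y'\|<b/6$.
4. Choose a stage $\eta_i>\max(q_i,r,r')$ at which the request $(\eta_{i-1},r,l,a_i,j_s)$ is considered.

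Then $(q_i,\eta_i)$ is a legal move. We check that the request is granted.

* (R1) holds: $j_s=\eta_{i-1}+1$ in the first round of the block, and $j_s=j(\eta_{i-1})$ in its other rounds.
* (R2) holds by (G1), since the blocks have distinct levels and block $s$ consists of $n_{j_s}$ atoms.
* (R3) holds by (G3), since $a(\xi_0)=0$ and the current position extends to a full play.

Thus $f_{\eta_i}=f$ and $b_{\eta_i}=b$.

After the last block, $[\xi_N]$ consists of $\xi_0$ and the nodes $\eta_i$. The vector $y'$ chosen in round $i$ lies in $Z_{\eta_i-1}$. So (4) gives $y'(\xi_N)=y'(\eta_{i-1})+bf(y')$. Replacing $y'$ by $y_{q_i}$ in these three terms, we obtain
$$\operatorname{Re}y_{q_i}(\xi_N)\ge-\frac b2+2b-3\cdot\frac b6=\theta_{j_s}a_i .$$

Let $Q_s$ be the set of the $q_i$ chosen in block $s$. Put
$$c_q=\frac1{\theta_{j_s}n_{j_s}}\quad(q\in Q_s),\qquad v=\sum_{s=1}^N\sum_{q\in Q_s}c_qx_q .$$
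The weights in block $s$ sum to $n_{j_s}$. Therefore
$$\|Tv\|\ge\operatorname{Re}(Tv)(\xi_N)\ge N.\tag{13}$$

**Step 4: estimates within one block.** We use Section 5 with $F_k=\{q_i:i\in A_k\}$, which is in $\mathcal S_\alpha$ by (G2). Take $\omega_k=1/n_{j_s}$ when the atom $A_k$ is in block $s$. Then $\tau(Q_s)=1$.

Fix $s$, write $m=j_s$, and let $\emptyset\ne E\subset Q_s$. Since $\tau(E)\ge1/n_m$, (1) gives
$$\max_{q\in E}c_q\le2^{-m}\tau(E)^{\rho_m}.\tag{14}$$
Lemma 7, applied to each nonempty $E\cap F_k$, gives
$$\|v_E\|\le2\tau(E)/\theta_m.\tag{15}$$
By (15) and (9), for every node $\gamma$,
$$\theta_m\sum_{\eta\in[\gamma]}a(\eta)\|v_{E\cap I_\eta}\|\le4\tau(E).\tag{16}$$

For $j(\eta)\ge m$ we have $b_\eta\le\theta_ma(\eta)$. So (14) and (16) verify (11) for subsets of $Q_s$, with $m$ in place of $j$, $C=2^{-m}$ and $C'=4$. Lemma 9 yields
$$\|v_E\|\le2^{1-m}\tau(E)^{\rho_m}+8\tau(E)\qquad(E\subset Q_s).\tag{17}$$

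**Step 5: the estimate for $v$.** We now verify (11) for the integer $j$ fixed in Step 3. Let $\emptyset\ne E\subset\bigcup_sQ_s$, and let $\gamma$ be any node. Put $E_s=E\cap Q_s$ and $u=\tau(E)^{\rho_j}$. Then $\sum_s\tau(E_s)=\tau(E)$ and $\sum_s2^{-j_s}\le1$. Since $\tau(E_s)\le1$ and $\rho_j<\rho_{j_s}<1$,
$$\tau(E_s)\le\tau(E_s)^{\rho_{j_s}}\le u.$$
In particular, $\max_{q\in E}c_q\le u$ by (14). We split the sum in (11) into four parts.

*(a) Nodes in $[\xi_N]$.* We have $b_{\xi_0}=0$, $E\cap I_{\eta_i}\subset\{q_i\}$ and $|f_{\eta_i}(x_{q_i})|<2^{-i}$. These nodes contribute at most $u$.

For the remaining nodes $\eta\in[\gamma]\setminus[\xi_N]$ we use
$$|f_\eta(v_{E\cap I_\eta})|\le\sum_s\|v_{E_s\cap I_\eta}\|,$$
and group the pairs $(\eta,s)$ by comparing $j(\eta)$ with $j_s$.

*(b) Pairs with $j\le j(\eta)<j_s$.* Here $b_\eta\le\theta_ja(\eta)$. By (17), (9), and (10) at level $j_s$, these pairs contribute at most
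$$\theta_j\sum_s\Big(8\cdot2^{-j_s}\tau(E_s)^{\rho_{j_s}}+16\tau(E_s)\Big)\le u+16\theta_j\tau(E).$$

*(c) Pairs with $j(\eta)>j_s$.* Here $b_\eta\le2^{-j_s}\theta_{j_s}a(\eta)$. By (16), these pairs contribute at most
$$\sum_s4\cdot2^{-j_s}\tau(E_s)\le4u.$$

*(d) Pairs with $j(\eta)=j_s$.* At most one value of $s$ occurs. Indeed, suppose $\eta,\eta'\in[\gamma]\setminus[\xi_N]$ have levels $j_s<j_{s'}$. Levels are nondecreasing along $[\gamma]$, so $\eta\in[\eta']$. By (3), the node $\xi_{s'-1}=j_{s'}-1$ belongs to $[\eta']$, and $\eta\le\xi_{s'-1}$. Hence $\eta\in[\xi_{s'-1}]\subset[\xi_N]$, a contradiction. By (16), these pairs contribute at most $4u$.

Adding up, (11) holds with $\psi(E)=11\tau(E)^{\rho_j}+16\theta_j\tau(E)$. Since $\tau(\bigcup_sQ_s)=N$, Lemma 9 and (13) give
$$N\le\|T\|\,\|v\|\le\|T\|\,(22N^{\rho_j}+32\theta_jN).$$
This holds for all $j$ and $N$. Dividing by $N$ and letting $N\to\infty$ gives $1\le32\theta_j\|T\|$ for every $j$. This is impossible, since $\theta_j\to0$. ∎

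**Corollary 11.** *For every operator $T$ on $Z$ and every test family $(x_q)_{q\in Q}$, there are $\lambda\in\mathbb K$ and an infinite $Q'\subset Q$ such that $\|Tx_q-\lambda x_q\|\to0$ along $Q'$.*

*Proof.* If $\bar x_q\to0$ along an infinite set, then $x_q\to0$ along that set by Lemma 8, and any $\lambda$ works.

Otherwise $\liminf\|\bar x_q\|>0$. Proposition 10 gives scalars $\lambda_q$ with $\operatorname{dist}(Tx_q-\lambda_qx_q,X)\to0$, and these scalars are bounded. Pass to an infinite set along which $\lambda_q\to\lambda$, and apply Lemma 8 to $T-\lambda I$. ∎

## 7. Proof of the main results

*Proof of Theorem A.* Section 3 shows that $Z$ is a separable infinite-dimensional $\mathcal L_{\infty,1+\varepsilon}$-space containing $X$ isometrically. Let $T$ be an operator on $Z$.

For $q\in\mathbb N$, let $U_q\subset\Delta$ be the set of sequences whose first $1$ is in position $q$. These sets are disjoint and $1_{U_q}\in D_q$. So the vectors $w_q=J_q1_{U_q}$ form a test family, and $\|w_q\|\ge1$. By Corollary 11, there are $\lambda$ and an infinite set $Q$ such that $W=T-\lambda I$ satisfies $\|Ww_q\|\to0$ along $Q$.

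Suppose $W$ is not weakly compact. Lemma 6 gives a test family $(x_q)_{q\in Q'}$ with $Q'\subset Q$ and $\inf\|Wx_q\|>0$. Apply Corollary 11 first to $(x_q)$ and then to $(x_q+w_q)$. We obtain scalars $\mu,\nu$ such that, in norm along a smaller infinite set,
$$Wx_q-\mu x_q\to0,\qquad W(x_q+w_q)-\nu(x_q+w_q)\to0.$$
The first relation forces $\mu\ne0$. Subtracting the relations and using $Ww_q\to0$ gives
$$(\mu-\nu)x_q-\nu w_q\to0.$$
Applying $W$, we get $(\mu-\nu)Wx_q\to0$, so $\mu=\nu$. But then $\mu w_q\to0$, contradicting $\|w_q\|\ge1$. Hence $W$ is weakly compact.

By the Dunford–Pettis property, $W$ is strictly singular and $W^2$ is compact. For the same reason, the identity of $Z$ is not weakly compact.

Finally, let $P=\lambda I+W$ be a projection. The equation $P^2=P$ shows that $(\lambda^2-\lambda)I$ is weakly compact, so $\lambda\in\{0,1\}$. Thus $P$ or $I-P$ is a weakly compact projection. That projection equals its square, so it is compact and has finite rank. Hence $Z$ is indecomposable. ∎

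*Proof of Corollary B.* One direction is Theorem A. Conversely, a copy of $c_0$ in a separable space is complemented by Sobczyk's theorem. Since $c_0\cong c_0\oplus c_0$, such a space is decomposable. ∎

**Corollary C.** *Every separable complex Banach space not containing $c_0$ embeds isometrically into a separable infinite-dimensional space on which every operator has a nontrivial closed invariant subspace.*

*Proof.* Write an operator on $Z$ as $T=\lambda I+W$. The case $W=0$ is trivial. If $W\ne0$ and $W^2=0$, use $\ker W$. Otherwise $T$ commutes with the nonzero compact operator $W^2$, so it has a nontrivial closed invariant subspace by Lomonosov's theorem [L]. ∎

**Remark (sharpness).** Argyros and Haydon [AH, Problem 9.6 in the arXiv version] also asked whether the superspace can always have the scalar-plus-compact property. The following elementary argument, for which no novelty is claimed, shows that it cannot.

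Let $Y$ be any Banach space containing $\ell_1\oplus\ell_2$. A surjection $\ell_1\to\ell_2$ is $2$-summing by Grothendieck's theorem. It therefore extends to an operator $Y\to\ell_2$ (see [DJT]). Composing with $\ell_2\subset Y$ gives a weakly compact, noncompact operator on $Y$. If this operator were $\lambda I$ plus a compact operator, then $\lambda\neq0$ and $Y$ would be reflexive, which is impossible since $Y\supset\ell_1$. So "weakly compact" cannot be improved to "compact" in Theorem A.

## References

[AK] F. Albiac, N. J. Kalton, *Topics in Banach Space Theory*, Graduate Texts in Mathematics 233, Springer.

[AA] D. Alspach, S. A. Argyros, Complexity of weakly null sequences, *Dissertationes Math.* 321 (1992).

[A7] S. A. Argyros, D. Freeman, R. Haydon, E. Odell, Th. Raikoftsalis, Th. Schlumprecht, D. Zisimopoulou, Embedding uniformly convex spaces into spaces with very few operators, *J. Funct. Anal.* 262 (2012), 825–849.

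[AGM] S. A. Argyros, I. Gasparis, P. Motakis, On the structure of separable $\mathcal L_\infty$-spaces, *Mathematika* 62 (2016); arXiv:1504.08223.

[AH] S. A. Argyros, R. Haydon, A hereditarily indecomposable $\mathcal L_\infty$-space that solves the scalar-plus-compact problem, *Acta Math.* 206 (2011), 1–54; arXiv:0903.3921.

[AMT] S. A. Argyros, S. Mercourakis, A. Tsarpalias, Convex unconditionality and summability of weakly null sequences, *Israel J. Math.* 107 (1998), 157–193.

[AR] S. A. Argyros, Th. Raikoftsalis, The cofinal property of the reflexive indecomposable Banach spaces, *Ann. Inst. Fourier* 62 (2012), 1–45.

[B] J. Bourgain, *New Classes of $\mathcal L^p$-Spaces*, Lecture Notes in Mathematics 889, Springer, 1981.

[BD] J. Bourgain, F. Delbaen, A class of special $\mathcal L_\infty$ spaces, *Acta Math.* 145 (1980), 155–176.

[DJT] J. Diestel, H. Jarchow, A. Tonge, *Absolutely Summing Operators*, Cambridge University Press, 1995.

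[GM] W. T. Gowers, B. Maurey, The unconditional basic sequence problem, *J. Amer. Math. Soc.* 6 (1993), 851–874.

[K] A. S. Kechris, *Classical Descriptive Set Theory*, Graduate Texts in Mathematics 156, Springer, 1995.

[KS] P. Koszmider, Z. Silber, On subspaces of indecomposable Banach spaces, arXiv:2408.12382.

[L] V. I. Lomonosov, Invariant subspaces of the family of operators that commute with a completely continuous operator, *Funkcional. Anal. i Priložen.* 7 (1973), 55–56.

[MR] B. Maurey, H. P. Rosenthal, Normalized weakly null sequence with no unconditional subsequence, *Studia Math.* 61 (1977), 77–98.
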